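# Convex hulls in anti-de Sitter space are determined by their boundary metrics, and by their bending

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mess's conjecture that a globally hyperbolic maximal compact anti-de Sitter 3-manifold is determined by the two hyperbolic metrics on the boundary of its convex core. We prove it in universal form, with no group action: a quasicircle in $\partial\mathrm{AdS}^3$ is determined by the gluing map of its convex hull. We also prove that every non-round acausal meridian is determined by its two bending laminations.

## 1. Introduction

Thurston conjectured that a quasifuchsian hyperbolic manifold is determined by the bending laminations of its convex core (when these are nonzero), and also by the induced metrics on the boundary of the core. Bonahon–Otal [BO] proved the bending conjecture for rational laminations, and Series [Se] for once punctured tori. Both conjectures are now theorems of Dular–Schlenker [DS1, DS2].

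Mess [Me] posed the same two problems for globally hyperbolic maximal compact (GHMC) anti-de Sitter manifolds. The best previous results known to me are the following.

- **Bending, closed surfaces.** Existence is due to Bonsante–Schlenker [BS]. Uniqueness is due to Prosanov–Schlenker–Smith [PSS].
- **Metrics, closed surfaces.** Existence is due to Diallo [Di]. Uniqueness was open. The analogous uniqueness is known for smooth strongly convex boundaries [PSS] and for ideal polyhedra [DMS].
- **No group action.** Existence theorems are due to Bonsante–Danciger–Maloni–Schlenker [BDMS] for metrics and Merlin–Schlenker [MS] for bending. Uniqueness was open in both cases.

We prove the three missing uniqueness statements.

All circle homeomorphisms below preserve orientation. A pair $(a,b)$ of them parametrizes an *acausal meridian* in $\partial \mathrm{AdS}^3=\mathbb{RP}^1\times\mathbb{RP}^1$. It is *round* if $ab^{-1}$ is Möbius, and a *quasicircle* if $ab^{-1}$ is quasisymmetric. Its convex hull is bounded by two pleated discs. We regard their bending laminations $\lambda_\pm$ as measures on pairs of points of the parameter circle. For a quasicircle, both discs are isometric to $\mathbb H^2$, and the isometries induce homeomorphisms $u_\pm$ from the parameter circle to $\partial\mathbb H^2$.

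Let $\mathcal T$ be the space of quasisymmetric homeomorphisms modulo postcomposition by Möbius maps. Its metric $d([a],[a'])$ is the least logarithmic dilatation of a quasiconformal extension of $a'a^{-1}$. Define
$$\Phi:\mathcal T^2\to\mathcal T^2,\qquad \Phi([a],[b])=([u_+],[u_-]).$$

**Theorem A.** *The map $\Phi$ is a homeomorphism. In particular, the gluing map $u_-u_+^{-1}$ determines a quasicircle up to isometry.*

The map $\Phi$ commutes with reparametrization. For each Fuchsian group $\Gamma$, it therefore restricts to a homeomorphism of the fixed set $\mathcal T(\Gamma)^2$. This covers surfaces with cusps and surfaces of infinite type. For closed surface groups, $\mathcal T(\Gamma)^2$ parametrizes GHMC manifolds [Me], so we obtain:

**Corollary (Mess's conjecture).** *Any two marked hyperbolic metrics on a closed oriented surface are induced on the boundary of the convex core of exactly one marked GHMC anti-de Sitter manifold.*

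**Theorem B.** *Let $(a,b)$ and $(a',b')$ be pairs of arbitrary circle homeomorphisms with the same $\lambda_+$ and the same $\lambda_-$. If $(a,b)$ is not round, then $a'a^{-1}$ and $b'b^{-1}$ are Möbius.*

For a once punctured torus group, Theorem B is the anti-de Sitter counterpart of Series's theorem. For closed surfaces it gives an elementary proof of the bending uniqueness in [PSS].

**Method.** We compare two curves through the winding number of $(a'-a,\,b'-b)$. One side of the convex hull bounds this number above by $1$, and the other bounds it below by $-1$. Moving one curve by isometries then forces congruence.

Index arguments of this kind go back to Cauchy, and appear in He–Schramm [HS]. In [PSS], the Poincaré–Hopf theorem is applied to infinitesimal deformations of smooth surfaces, using a field that generically does not vanish on the limit curve. Section 3 is a nonlinear counterpart for pleated surfaces. It is motivated by the classical use, as in Pogorelov's work, of the difference of two isometric embeddings. Approximation by cocompact groups, used in Section 5, also appears in [BDMS].

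## 2. Preliminaries

### 2.1. Matrices

Write the circle as $\mathbb R/\pi\mathbb Z$, where $\theta$ is the line through $e(\theta)=(\cos\theta,\sin\theta)$. We lift homeomorphisms to $\mathbb R$. Let $G$ be the group of lifted Möbius maps. Each $g\in G$ determines a matrix $g\in SL_2\mathbb R$ such that $g\,e(\theta)$ is a positive multiple of $e(g(\theta))$.

We use the Klein disc $\mathbb D$, in which $\theta$ is the boundary point $e(2\theta)$. *Centering at $s\in\mathbb D$* means changing coordinates by an isometry taking $s$ to $0$. A half circle has length $\pi/2$.

Write a real $2\times2$ matrix as
$$M=t+\rho J+\Sigma(S),\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \Sigma(S)=\begin{pmatrix}-S_2&S_1\\S_1&S_2\end{pmatrix},$$
and put
$$Q_M(\theta)=\det(e(\theta),Me(\theta))=\rho+S\cdot e(2\theta).$$
A traceless $M$ generates the vector field $Q_M\partial_\theta$. We also identify it with the affine function $\rho+S\cdot s$ on $\mathbb D$.

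For $p<q<p+\pi$, define traceless matrices by
$$Q_{X_{[p,q]}}(\theta)=\frac{2\sin(\theta-p)\sin(q-\theta)}{\sin(q-p)},\qquad Q_{N_p}(\theta)=2\sin^2(\theta-p).$$
Then $X_{[p,q]}^2=1$, $X_{[q,p+\pi]}=-X_{[p,q]}$, and
$$\partial_qX_{[p,q]}=\frac{N_p}{\sin^2(q-p)},\qquad \partial_pX_{[p,q]}=\frac{-N_q}{\sin^2(q-p)},\qquad Q_M(p)=-\tfrac12\operatorname{tr}(MN_p).\tag{1}$$

### 2.2. Earthquakes

Let $\lambda$ be a measured lamination on $\mathbb D$. Starting at a base point off the atomic leaves, form the ordered products solving $g^{-1}dg=\pm X\,d\lambda$ along segments. Here $X=X_I$, where $I$ is the arc ahead of the leaf being crossed. An atom of mass $\mu$ contributes $e^{\pm\mu X}$. The earthquake boundary map is $E_{\pm\lambda}(\xi)=\lim g(s)(\xi)$, as $s\to\xi$ along a ray. It is defined up to postcomposition by $G$.

We use the following standard facts [Th, Me, EM, BB, Sa]. We fix the labels $\pm$ and the scale of bending measures so that (F1) holds.

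**(F1)** For every pair $(a,b)$, we have $a=E_{2b_*\lambda_+}\circ b$ and $b=E_{2a_*\lambda_-}\circ a$. For a quasicircle, take $u_+$ as parameter and put $\lambda=\lambda_+$. Then $a=E_\lambda$ and $b=E_{-\lambda}$. The same holds for $u_-,\lambda_-$, with $a$ and $b$ exchanged.

A *frame* at $s$ is the pair $(g_L,g_R)$ of values at $s$ of the products defining $a=E_\lambda$ and $b=E_{-\lambda}$. On an atomic leaf we allow any fraction of the atom, the same in both products. Put
$$f_L=g_L^{-1}a,\qquad f_R=g_R^{-1}b.$$

**(F2)** We have $f_R\le \mathrm{id}\le f_L$. Each map fixes exactly the points separated from the frame by no mass. These include the ideal points of the leaf or gap through $s$. Hence, centered at $s$, we have $f_L-f_R<\pi/2$. The maps $g_Lg_R^{-1}$, which represent support planes, are exactly the $\Pi\in G$ with $\Pi\le ab^{-1}$ and equality at two or more points of the circle.

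**(F3)** The map $E_{\pm\lambda}$ is quasisymmetric if and only if $\lambda$ is *bounded*, meaning that the masses crossing unit segments are bounded. Each bound controls the other. For uniformly bounded laminations, weak convergence is equivalent to uniform convergence of the normalized boundary maps.

**(F4)** If $E_{\pm\lambda}$ is a homeomorphism, it is the uniform limit of the maps obtained by keeping only the leaves meeting larger and larger balls. If $\lambda_n\to\lambda$ weakly and $s_n\to s\in\mathbb D$, frames at $s_n$ subconverge to frames at $s$. The boundary maps converge uniformly if, in addition, the $\lambda_n$ are uniformly bounded or are supported in a fixed compact set of geodesics.

**Lemma 2.1.** *Almost every $s\in\mathbb D$ is regular, in the following sense. After centering at $s$, there is a symmetric matrix $C\ge0$ such that all frames at points $z\to0$ satisfy*
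$$g_L(z)=g_L(0)(1+\Sigma(Cz))+o(|z|),\qquad g_R(z)=g_R(0)(1-\Sigma(Cz))+o(|z|).$$

*Proof.* Orient each $X$ away from the base point. The function $\int\max(X(s),0)\,d\lambda$ is convex, and the integral $\int X\,d\lambda$ between two frames is a difference of its supporting affine functions. By Alexandrov's theorem, its subdifferential is differentiable almost everywhere. Centered at such a point, the integral from $0$ to $z$ is $\Sigma(Cz)+o(|z|)$.

The leaves crossing $[0,z]$ are disjoint, so their matrices $X$ are close to each other when $z$ is small. Their total mass is therefore $O(|z|)$, and the ordered products equal $1\pm\int X\,d\lambda+O(|z|^2)$. ∎

### 2.3. The winding number

Given $(a,b)$ and $(a',b')$, a *position* is a replacement of $(a',b')$ by $(\alpha a',\beta b')$ with $\alpha,\beta\in G$. We keep the notation $a',b'$ and set
$$A=a'-a,\qquad B=b'-b.$$
A *common point* is a common zero of $A$ and $B$. If there is none, let $w$ be the winding number of $(A,B)$ about $0$.

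Call $A$ *generic* if it has finitely many zeros $\xi_j$ on the circle and changes sign at each. Since $A$ is continuous and of bounded variation, almost all its level sets are finite. It also has only countably many local extreme values. So almost every rotation $\alpha$ makes $A$ generic. In that case
$$2w=\sum_j\epsilon_j\operatorname{sign}B(\xi_j),\tag{2}$$
where the signs $\epsilon_j=\pm1$ depend only on the sign pattern of $A$.

## 3. An index inequality for isometric pleated planes

Let $\lambda,\lambda'$ be bounded laminations on the same disc, and let
$$(a,b)=(E_\lambda,E_{-\lambda}),\qquad (a',b')=(E_{\lambda'},E_{-\lambda'}).$$

Call $\lambda,\lambda'$ *compatible* if there is $c>0$ with the following property. Centered at any $s$, and for any frames of the two laminations at $s$,
$$f_L'(\xi^+)-f_R(\xi^-)<\frac\pi2,\qquad f_L(\xi^+)-f_R'(\xi^-)<\frac\pi2\tag{3}$$
whenever $0\le\xi^+-\xi^-\le c$. We assume compatibility throughout this section.

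A position is *admissible* if there are two disjoint closed arcs, each written $[\xi^-,\xi^+]$ with a marked interior point $\xi$, such that:

1. centered at any $s$, at least one of the arcs has length less than $c$;
2. for each arc, the images of $(\xi,\xi^+)$ under $a$ and $a'$ intersect, and so do the images of $(\xi^-,\xi)$ under $b$ and $b'$.

Admissibility is an open condition. Every position with two common points is admissible: take small arcs around them.

For frames at $s$, put $M_L=g_L^{-1}g_L'$ and $M_R=g_R^{-1}g_R'$. For each of these matrices set
$$v=S+\rho s.$$
This is the class of its traceless part modulo infinitesimal rotations about $s$. It transforms under isometries as a section of an oriented plane bundle. We say there is a *coincidence* at $s$ if $(t_L,v_L)$ is a positive multiple of $(t_R,-v_R)$.

**Lemma 3.1.** *Suppose that, centered at $s$, an arc satisfies condition 2 and (3). Then $v_L=0$ implies $t_L>0$, and $v_R=0$ implies $t_R>0$. At a coincidence, $t_L,t_R>0$.*

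*Proof.* Condition 2 gives $o_R,o_R'\le\xi\le o_L,o_L'$ with $M_L(o_L')=o_L$ and $M_R(o_R')=o_R$. By (3), both $o_L'-o_R$ and $o_L-o_R'$ are less than $\pi/2$.

Use the rotated standard bases starting with $e(o_L')$ in the source and $e(o_L)$ in the target. Then $M_L$ is upper triangular, with positive diagonal entries $\kappa,\tilde\kappa$. The quadratic form $\phi(\theta)=e(\theta)\cdot M_Le(\theta)$ satisfies
$$\phi(o_L')=\kappa\cos(o_L-o_L'),\qquad \phi(o_L+\tfrac\pi2)=\tilde\kappa\cos(o_L-o_L').\tag{4}$$
Both values are positive. Likewise, the form of $M_R^{-1}$ is positive at $o_R$ and $o_R'+\pi/2$. The matrices of these two forms are $t_L+\Sigma(v_L)$ and $t_R-\Sigma(v_R)$, which proves the first assertion.

At a coincidence the forms are positively proportional. If $t_L\le0$, then $\{\phi>0\}$ is an arc of length at most $\pi/2$. It must then contain both $[o_R,o_L']$ and $[o_R',o_L]+\pi/2$. This gives $2t_L=\phi(\xi)+\phi(\xi+\pi/2)>0$, a contradiction. ∎

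A coincidence is *simple* if $s$ is regular for both laminations and, centered at $s$, we have $\rho_L/t_L+\rho_R/t_R\ne0$.

**Proposition 3.2.** *Every admissible position without common points has $w\le1$. If an admissible position has a simple coincidence, then all sufficiently nearby positions without common points have $w\le0$.*

*Proof.* **Step 1: the local index.** Consider a coincidence at a regular point, centered at $0$, and put $V=t_Rv_L+t_Lv_R$. Rescale the matrices by positive constants so that $t_L=t_R=1$ and $S_R=-S_L$ at $0$. With $\Omega=\Sigma(C\,ds)$ and $\Omega'=\Sigma(C'ds)$,
$$dM_L=-\Omega M_L+M_L\Omega',\qquad dM_R=\Omega M_R-M_R\Omega'.$$
Using $J\Sigma(S)=\Sigma(JS)=-\Sigma(S)J$, we obtain $dt_L=dt_R$ and
$$dV=\big[(\rho_L+\rho_R)+(\rho_L-\rho_R)J(C+C')\big]ds.$$
Hence
$$\det dV=(\rho_L+\rho_R)^2+(\rho_L-\rho_R)^2\det(C+C')\ge0.\tag{5}$$
The inequality is strict at a simple coincidence.

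**Step 2: smoothing.** Keep only the leaves meeting a large ball. Compatibility persists, because deleting leaves decreases $f_L-\mathrm{id}$ and $\mathrm{id}-f_R$. Approximate the truncated laminations by finite ones with distinct endpoints. Then spread each atom, with smooth density, over a thin band of parallel chords. The resulting frames are smooth on $\overline{\mathbb D}$. By (F4), good approximations preserve $w$ and condition 2.

For all sufficiently good approximations, at every $s$ one of the two arcs satisfies (3). Otherwise, take a sequence of failures $s_n\to s$.

- If $s\in\mathbb D$, then (F4) contradicts compatibility.
- If $s\in\partial\mathbb D$, choose the arc not containing $s$. The frames are bounded, so the four maps $f$ subconverge to homeomorphisms. These fix $s$, because the leaves crossing $[s_n,s]$ have bounded total mass and their vector fields tend to zero at $s$. Thus the two intervals measured in (3) stay away from $s$. Their lengths, centered at $s_n$, tend to zero, a contradiction.

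The maps $f$ do not depend on the position, so Lemma 3.1 also applies after small changes of position.

A simple coincidence leaves a coincidence for good approximations in all nearby positions. Indeed, on a small circle around it, $V$ is close to its invertible linearization for every choice of frames. By (F4), the approximating $V$ has degree one on that circle, and $t_L,t_R>0$ inside.

It therefore suffices to show, in the smooth case and after a small change of position, that the number of coincidences is at most $1-w$.

**Step 3: a vector field on the closed disc.** For a boundary point $\theta$, one of the two arcs lifts into $(\theta,\theta+\pi)$. Condition 2 gives, at its marked point,
$$a'(\xi)<a(\theta)+\pi,\qquad b(\theta)<b'(\xi),\tag{6}$$
and the same inequalities with primes exchanged. In particular $|A|,|B|<\pi$.

At $s=e(2\theta)$, the number $v_L\cdot s=Q_{M_L}(\theta)$ is a positive multiple of $\sin A(\theta)$, so it has the sign of $A(\theta)$. If it vanishes, $M_L$ has a positive eigenvalue, so $t_L>0$. The same holds for $M_R$ and $B$.

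Set
$$\|v\|_s^2=(1-|s|^2)|v|^2+(v\cdot s)^2,\qquad k=\frac1{t+\sqrt{t^2+\|v\|_s^2}},\qquad W=k_Lv_L+k_Rv_R.$$
By Lemma 3.1 and the preceding paragraph, $k_L,k_R$ are smooth and positive on $\overline{\mathbb D}$. The identity
$$(1-\|kv\|_s^2,\ 2kv)=2k\,(t,v)$$
shows that $kv$ is a stereographic coordinate of the ray through $(t,v)$. So the zeros of $W$ are exactly the coincidences. Where $t>0$, the coordinate change $kv\mapsto v/t$ is odd and preserves orientation. Hence at interior zeros $\det dW$ has the sign of $\det dV$.

The value $W(s)$ depends submersively on the position. By Sard's theorem, we may assume that $W$ has no boundary zeros and only nondegenerate interior zeros. By (5), each has index $+1$. Writing $W=\tau s+\sigma Js$ on the boundary, we get
$$\#\{\text{coincidences}\}=1+\operatorname{wind}(\tau,\sigma).\tag{7}$$

**Step 4: the boundary.** The function $\tau$ is a combination of $A$ and $B$ with positive continuous coefficients. Thus $\operatorname{wind}(\tau,A)=-w$, and $AB<0$ at zeros of $\tau$. We claim:

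$(*)$ If $\tau=0$ and $\sigma A<0$, then $\sigma\dot\tau>0$.

At each such point, $(\tau,\sigma)$ crosses the vertical axis clockwise and $(\tau,A)$ crosses it counterclockwise. Elsewhere the linear homotopy between the two loops avoids $0$. So $(*)$ gives $\operatorname{wind}(\tau,\sigma)\le-w$, and (7) finishes the proof.

To prove $(*)$, write each matrix as $(m_{ij})$ in the moving basis $e(\theta),Je(\theta)$. Then $v\cdot s=m_{21}$ and $v\cdot Js=(m_{22}-m_{11})/2$. Where $AB<0$, put
$$x=\frac{m_{11}}{m_{21}}=\cot(M(\theta)-\theta),\qquad y=\frac{m_{22}}{m_{21}}=-\cot(M^{-1}(\theta)-\theta),$$
$$\Delta x=x_L-x_R,\qquad \Delta y=y_L-y_R,\qquad H=x_L+y_L+x_R+y_R.$$
We have $x+y=2t/m_{21}$, and $r\mapsto (r+\sqrt{r^2+1})^{-1}$ has negative derivative. So $\tau$ is a smooth positive multiple of $-H$. At a zero of $\tau$,
$$\sigma=\tfrac12k_Lm^L_{21}(\Delta y-\Delta x).$$
Thus the hypothesis $\sigma A<0$ means $\Delta x>\Delta y$.

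By (6) and (F2),
$$M_L^{-1}(\theta)+\pi>f_L'(\xi)\ge f_R'(\xi)>M_R^{-1}(\theta).$$
Hence $\Delta y>0$ when $A>0>B$. Exchanging primes gives $\Delta x<0$ when $A<0<B$.

In the moving basis, $g_L^{-1}\dot g_L=-g_R^{-1}\dot g_R$ has the form $Z=\begin{pmatrix}-\mu&z\\0&\mu\end{pmatrix}$ with $\mu\ge0$. This is because its vector field vanishes at $\theta$ and has nonnegative derivative there. Define $Z'$ likewise. The matrix of $M_L$ in the moving basis has derivative $M_LJ-JM_L-ZM_L+M_LZ'$, which gives
$$\frac{d}{d\theta}(x_L+y_L)=x_L^2-y_L^2+2\mu x_L+2\mu'y_L-z+z'.$$
For $M_R$, the last four terms change sign. Adding, at $H=0$ we find
$$\dot H=\tfrac12\big((\Delta x)^2-(\Delta y)^2\big)+2\mu\,\Delta x+2\mu'\Delta y.$$
If $A>0$, then $\Delta x>\Delta y>0$, so $\dot H>0$. If $A<0$, then $\Delta y<\Delta x<0$, so $\dot H<0$. In both cases $\dot\tau$ has the sign of $-A$, which proves $(*)$. ∎

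## 4. Rigidity of compatible pairs

**Proposition 4.1.** *Suppose $\Phi(p)=\Phi(p')$. Suppose also that $\lambda_+,\lambda_+'$ are compatible in the coordinate $u_+$, and $\lambda_-,\lambda_-'$ are compatible in the coordinate $u_-$. Then $p=p'$.*

*Proof.* Proposition 3.2 applies to both sides of the hull. Exchanging $a$ and $b$ reverses $w$. So near a position with two common points, $|w|\le1$ wherever $w$ is defined.

**Step 1: a position with two common points $\xi_1,\xi_2$ has no simple coincidence on either side.**

Otherwise $w$ takes at most two values nearby. We produce three.

After a small translation fixing $a(\xi_1)$ and $a(\xi_2)$, the function $A$ is not identically zero near either $\xi_i$. Choose $\eta_i$ close to $\xi_i$ with $A(\eta_i)\ne0$. Perturb $\alpha$ so that $A(\xi_i)A(\eta_i)<0$ and $A$ is generic. Then $A$ has a zero $\zeta_i$ close to each $\xi_i$.

Perturb $\beta$ so that $B$ vanishes at $\zeta_1,\zeta_2$ and at no other zero of $A$. Further small changes of $\beta$ give all four sign patterns at $\zeta_1,\zeta_2$. By (2), $w$ takes three values.

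**Step 2: constructing coincidences.** Work on either side, and center at a point $s$ regular for both laminations. Say that $s$ *moves* $\xi_0$ if $\xi_0$ is not fixed by all four maps $f_L,f_R,f_L',f_R'$.

We claim that in this case, for all distinct $\xi_1,\xi_2$ near $\xi_0$, some Möbius map $M$ satisfies
$$Mf_L'(\xi_i)=f_L(\xi_i),\qquad Mf_R(\xi_i)=f_R'(\xi_i)\qquad(i=1,2).\tag{8}$$

Consider pairs of matrices with $M-\hat M\in\mathbb RJ$ and
$$Me(f_L'(\xi_i))\in\mathbb R\,e(f_L(\xi_i)),\qquad \hat Me(f_R(\xi_i))\in\mathbb R\,e(f_R'(\xi_i)).$$
These are four linear equations in five unknowns, so there is a nonzero solution. We first show that, for $\xi_i$ near $\xi_0$, the four scalar multipliers are nonzero and have the same sign.

Take any sequence of unit-norm solutions with $\xi_i\to\xi_0$, and pass to a limit $(M,\hat M)$. Write $o_L=f_L(\xi_0)$, and similarly for the other three maps. Let $\kappa,\tilde\kappa$ be the diagonal entries of $M$ in the bases used for (4).

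If $\kappa\ne0$, both multipliers of the approximating matrices eventually have the sign of $\kappa$, and their determinants are positive. If $\tilde\kappa\ne0$, the same holds with $\tilde\kappa$, by considering adjugates. In particular $\kappa\tilde\kappa\ge0$. The same reasoning applies to $\hat M$.

The matrices $M,\hat M$ have the same quadratic form $\phi$. By (4), their four diagonal entries have the signs of the values $\phi_1,\dots,\phi_4$ of $\phi$ at
$$o_R<o_L'<o_R'+\tfrac\pi2<o_L+\tfrac\pi2\quad(<o_R+\pi).$$
These inequalities are strict by (F2) and because $s$ moves $\xi_0$. We have shown $\phi_1\phi_3\ge0$ and $\phi_2\phi_4\ge0$.

The form $\phi$ is affine in $e(2\theta)$, and the two diagonals of this quadrilateral cross. Hence
$$c_1\phi_1+c_3\phi_3=c_2\phi_2+c_4\phi_4\qquad\text{with all }c_i>0.$$
If the common value were zero, then $\phi=0$ and $M,\hat M\in\mathbb RJ$. Since $|o_L-o_L'|$ and $|o_R-o_R'|$ are less than $\pi/2$, this would force $M=\hat M=0$. So the common value is nonzero, and all four multipliers eventually have its sign.

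For $\xi_i$ near $\xi_0$ we may thus take the multipliers positive. Then both determinants are positive. There is a position with common points $\xi_1,\xi_2$ in which $M_L$ and $M_R^{-1}$ are positive multiples of $M$ and $\hat M$. It has a coincidence at $s$, which is simple unless $M=\hat M$. Step 1 now gives (8).

**Step 3: two alternatives.** In $\mathbb P(\mathbb R^2\otimes\mathbb R^2)$, let $\ell(\xi)$ be the line joining
$$e(f_L(\xi))\otimes e(f_L'(\xi))\quad\text{and}\quad e(f_R'(\xi))\otimes e(f_R(\xi)).$$
For $\xi$ near $\xi_0$, it meets the quadric of rank one tensors only in these two points, so the lines are distinct. By (8), any two of them lie in the kernel of a functional $u\otimes u'\mapsto\det(u,Mu')$.

Pairwise coplanar lines either all lie in one plane or all pass through one point. This gives two alternatives.

**(I)** One $M$ satisfies (8) for all $\xi$ near $\xi_0$. Then $a'a^{-1}$ and $b'b^{-1}$ are Möbius near $a(\xi_0)$ and $b(\xi_0)$.

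**(II)** All the lines pass through a point $O$, necessarily off the quadric. Regard $u\otimes u'$ as the map $z\mapsto\det(u',z)u$. Then $O$ is a projective map sending $f_R(\xi)$ to $f_L(\xi)$ and $f_L'(\xi)$ to $f_R'(\xi)$. It preserves orientation, and by monotonicity it has a lift with
$$Of_R=f_L,\qquad Of_L'=f_R'+\pi\tag{9}$$
near $\xi_0$. In particular $ab^{-1}$ and $a'b'^{-1}$ are Möbius on the corresponding arcs.

**Step 4: conclusion.** A locally Möbius circle homeomorphism is Möbius. So if $p\ne p'$, the conclusion of (I) fails at some $\xi_0$. We show that both curves are then round. This is a contradiction, since it gives $p=([u_+],[u_+])=p'$.

Suppose first that no regular point on either side moves $\xi_0$. Then every leaf of all four laminations ends at $\xi_0$. Send $a(\xi_0)$ and $b(\xi_0)$ to $\infty$. By (F2), $ab^{-1}$ is both a supremum and an infimum of affine maps, so it is affine. The same holds for $a'b'^{-1}$.

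Otherwise (II) holds for some $s$. So $ab^{-1}$ and $a'b'^{-1}$ are Möbius over a fixed arc $I$ around $\xi_0$. For every regular $s$ moving $\xi_0$, on either side, (9) then holds on all of $I$.

By (F2), $O$ displaces points of $f_R(I)$ by less than $\pi/2$, and points of $f_L'(I)$ by more than $\pi/2$. So these intervals are disjoint. But compatibility gives
$$f_L'-\mathrm{id}<\tfrac\pi2-c,\qquad \mathrm{id}-f_R<\tfrac\pi2-c.$$
If $s$ is close to $\xi_0$, then $I$ has length greater than $\pi-2c$, and both intervals contain its midpoint. Therefore no regular point in a small half-plane $U$ around $\xi_0$ moves $\xi_0$. Every leaf meeting $U$ thus ends at $\xi_0$.

Let $\Pi_0\in G$ agree with $ab^{-1}$ on $b(I)$. For frames of $\lambda_+$ in $U$, the map $g_Lg_R^{-1}\le ab^{-1}$ touches $\Pi_0$ at $b(\xi_0)$, so it has the same derivative there. Crossing positive mass of leaves ending at $\xi_0$ would change that derivative. Hence no leaf meets $U$, and $\Pi_0=g_Lg_R^{-1}\le ab^{-1}$ everywhere.

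The other side gives $\Pi_0\ge ab^{-1}$. So $(a,b)$ is round, and by the same argument so is $(a',b')$. ∎

## 5. Proof of Theorem A

Give $\mathcal T^2$ the maximum metric. Write $|p|=d([a],[b])$ and $o=([\mathrm{id}],[\mathrm{id}])$. Quasisymmetric reparametrization preserves $d$ and commutes with $\Phi$.

Normalized uniformly quasisymmetric families are precompact for uniform convergence. Along such limits $d$ is lower semicontinuous, and $\Phi$ is continuous by (F1) and (F3). We also use a consequence of the Beurling–Ahlfors extension theorem:

**(BA)** If $h_n$ are uniformly quasisymmetric and $d([h_n],[\mathrm{id}])\ge\varepsilon>0$, then after pre- and postcomposition by Möbius maps they subconverge to a non-Möbius map.

**Lemma 5.1** (compare [BDMS]). *A bound on $d([u_+],[u_-])$ gives a bound on $|p|$.*

*Proof.* Take a sequence of counterexamples with $u_+=\mathrm{id}$; we omit the index. By (F3), there are segments of length tending to zero that cross $\lambda_+$-mass tending to infinity. Center at a frame dividing this mass in half, and normalize that frame to be the identity. Rotate so that the crossing leaves converge to the geodesic with ends $0,\pi/2$.

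On each interval $I_j=(j\pi/2,(j+1)\pi/2)$ we then have
$$a\to(j+1)\pi/2,\qquad b\to j\pi/2.$$
The maps $a,b$ have common fixed points tending to each $j\pi/2$. So the graph of $h=ab^{-1}$ converges to the staircase with value $(j+1)\pi/2$ on $I_j$.

Fix a small $\varepsilon>0$, and let $\psi_t$ be the flow of $\cos2\theta\,\partial_\theta$. For $|t|\le\varepsilon$, choose the least constant $r$ with $\Pi_t=\psi_t+r\ge h$. Late in the sequence, contact occurs only near $0$ or $\pi/2$. It occurs only near $0$ when $t=-\varepsilon$, and only near $\pi/2$ when $t=\varepsilon$. By connectedness, some $\Pi_t$ has contact near both.

Letting $\varepsilon\to0$, we obtain maps $\Pi\ge h$ with two contact points that converge to $\theta\mapsto\theta+\pi/2$. By (F2) for the other side, there is $g\in G$ with
$$\Pi^{-1}a\le gu_-\le b.$$
So $gu_-\to j\pi/2$ on $I_j$. The cross-ratio of two points of $I_0$ and two points of $I_1$ degenerates. This contradicts uniform quasisymmetry of $u_-$. ∎

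**Lemma 5.2.** *The map $\Phi$ is continuous, and $\Phi^{-1}(o)=\{o\}$. For each $K$ there is $\delta>0$ such that:*

*(a) if $|p|\le K$, $d(p,p')\le\delta$ and $\Phi(p)=\Phi(p')$, then $p=p'$;*

*(b) for each $0<\varepsilon\le\delta$ there is $\eta>0$ such that $|p|\le K$ and $d(p,p')=\varepsilon$ imply $d(\Phi(p),\Phi(p'))\ge\eta$.*

*Proof.* For (a), Proposition 4.1 reduces us to proving compatibility when $\delta$ is small. Suppose (3) fails with $c=1/n$ for pairs with $d(p_n,p_n')\to0$. Center at the points of failure, and take limits using (F3) and (F4).

The limits $f_L$ and $f_L'$ differ by a Möbius map, so the two limit laminations agree. All four limit maps therefore fix the ideal points of the leaf or gap through $0$. The complementary arcs have length at most $\pi/2$. Hence $f_L'-f_R<\pi/2$ and $f_L-f_R'<\pi/2$ everywhere, contradicting uniform convergence.

The same argument shows that every bounded lamination is compatible with the zero lamination. Thus $\Phi^{-1}(o)=\{o\}$.

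Suppose (b) fails along a sequence. Reparametrize so that a coordinate of $p_n$ realizing the distance is the identity, and apply (BA). The limits satisfy $p\ne p'$, $|p|\le K$, $d(p,p')\le\varepsilon$ and $\Phi(p)=\Phi(p')$. This contradicts (a).

If continuity failed, applying (BA) in the same way to a coordinate of $\Phi$ would give equal limits $p=p'$ with different images. ∎

**Lemma 5.3.** *With $K,\varepsilon,\eta$ as above, suppose $|p|\le K$ and $d(m,\Phi(p))<\eta$. Then $m$ has a preimage within distance $\varepsilon$ of $p$.*

*Proof.* First let $\Gamma$ be a closed surface group. The restriction of $\Phi$ to the finite-dimensional cell $\mathcal T(\Gamma)^2$ is continuous, locally injective and proper, by Lemmas 5.1 and 5.2. By invariance of domain it is a covering of this cell, hence a homeomorphism. This already proves the Corollary.

Now reparametrize so that $b=\mathrm{id}$. By residual finiteness, choose closed surface groups $\Gamma_n$ whose Dirichlet domains at $0$ exhaust the Poincaré disc. Restrict an extremal Beltrami coefficient of $a$ to each domain, and extend it equivariantly. This gives $p_n\in\mathcal T(\Gamma_n)^2$ with $|p_n|\le K$, whose normalized representatives converge uniformly to those of $p$.

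The coordinates $u_{n,\pm}$ of $\Phi(p_n)$ converge uniformly to $u_\pm$. So the nontrivial elements of the Fuchsian groups $u_{n,\pm}\Gamma_nu_{n,\pm}^{-1}$ leave every compact set, and their Dirichlet domains also exhaust the disc.

Write $m=([h_+u_+],[h_-u_-])$, where $h_\pm$ has an extension of logarithmic dilatation less than $\eta$. Make its Beltrami coefficient equivariant under these groups in the same way, and multiply it by $t\in[0,1]$. We obtain a path $m_n^t$ in $\mathcal T(\Gamma_n)^2$ that starts at $\Phi(p_n)$ and stays at distance less than $\eta$ from it. Moreover $m_n^1\to m$ uniformly.

Lift this path, starting at $p_n$. By Lemma 5.2(b), the lift never reaches distance $\varepsilon$ from $p_n$. A uniform subsequential limit of its endpoints is the required preimage. ∎

*Proof of Theorem A.* Join $o$ to a given $m$ by a path. By Lemma 5.1, all preimages of the path satisfy $|p|\le K$ for some $K$. Take $\varepsilon=\delta/2$, and subdivide the path as $o=m_0,\dots,m_N=m$, with steps shorter than $\eta$.

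The point $m_0$ has exactly one preimage. Suppose $m_j$ has exactly one preimage $p_j$. By Lemma 5.3, $m_{j+1}$ has a preimage. Applied in the reverse direction, the lemma shows that every preimage of $m_{j+1}$ lies within $\varepsilon$ of $p_j$. By Lemma 5.2(a), there is only one.

Thus $\Phi$ is a continuous bijection. Its inverse is continuous by Lemma 5.3. ∎

## 6. Proof of Theorem B

This section is independent of Sections 3–5 and does not use quasisymmetry.

**Proposition 6.1.** *Suppose that homeomorphisms $a,b,a',b'$ satisfy $b=E_{a_*\lambda}\circ a$ and $b'=E_{a'_*\lambda}\circ a'$ for the same $\lambda$. In every position without common points, $w\le1$.*

*Proof.* By (F4), we may assume that $\lambda$ is finite, with distinct endpoints.

**Removing short leaves.** Suppose a leaf cuts off an arc $I$ such that the lifted intervals $a(I),a'(I)$ have disjoint interiors. Then $A\ne0$ on $I$. Decrease the weight of the leaf to zero, changing $b,b'$ only on $I$. This preserves $w$. If instead $b(I),b'(I)$ have disjoint interiors, remove the leaf by changing $a,a'$ on $I$.

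After finitely many removals, every leaf with endpoints $p<q<p+\pi$ satisfies
$$a'(p)<a(q)<a'(p)+\pi,\qquad b'(p)<b(q)<b'(p)+\pi,\tag{10}$$
and the same inequalities with primes exchanged. Perturb the position so that $A\ne0$ at all endpoints.

**Intermediate leaves.** For an arc $I=[p,q]$ cut off by a leaf, put
$$X=X_{a(I)},\qquad X'=X_{a'(I)},\qquad Y_I=X+X'.$$
By (10), $Q_{Y_I}$ has one zero $P(p)$ between $a(p)$ and $a'(p)$, and one zero $P(q)$ between $a(q)$ and $a'(q)$. It is positive between them. At $P(p)$, the field $Q_X$ has the sign of $A(p)$, and $Q_{X'}$ has the opposite sign.

By (1), $Q_{Y_I}$ increases pointwise with $I$. So $P$ preserves the order of the endpoints. Extend it to a homeomorphism, and replace it by the pointwise median of $P,a,a'$. Then $P$ lies between $a$ and $a'$ everywhere.

For each complementary face $F$ of $\lambda$, let $g_F,g_F'\in G$ satisfy $b=g_Fa$ and $b'=g_F'a'$ on its ideal boundary. For each leaf bounding $F$, let $I$ be the arc on the side away from $F$. Put
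$$M_F=g_F^{-1}g_F',\qquad D_F=g_F'-g_F,\qquad \tau_{F,I}=\tfrac12\operatorname{tr}(M_FY_I).$$
Here $D_F$ is a difference of functions on $\mathbb R$, and $Q_{M_F}$ has the sign of $\sin D_F$.

Crossing a leaf of weight $\mu$ replaces $M_F$ by $e^{-\mu X}M_Fe^{\mu X'}$. Since $X'Y_I=Y_IX$, the trace against $Y_I$ is unchanged. The adjacent face uses $-Y_I$, so *the two values of $\tau$ at a leaf are opposite*. By a small change of $\beta$, assume that all the $\tau$ are nonzero, and that each $D_F\circ P$ is nonzero at the endpoints.

**Sign changes around a face.** Go around $F$, recording the sign of $D_F\circ P$ along its ideal arcs and the sign of $\tau_{F,I}$ at its leaves. We claim there are at most two sign changes.

Suppose $D_F$ has a zero. Then $|D_F|<\pi$. By (1), the recorded signs are those of the linear functional $-\frac12\operatorname{tr}(M_F\,\cdot)$ on the matrices $N_{P(\xi)}$ and $-Y_I$. These are supporting affine functions of the convex region spanned by the $P$-images of the ideal arcs of $F$. They occur in cyclic order on the boundary of its dual convex cone. A linear functional changes sign at most twice there.

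Otherwise, say $D_F>0$ everywhere; the negative case is the same. For a bounding leaf with outer arc $[p,q]$, (10) puts both $g_F'(a(q))$ and $g_F(a(q))$ in $(b'(p),b'(p)+\pi)$. So $D_F(a(q))<\pi$, and $Q_{M_F}(a(q))>0$. Similarly $Q_{M_F}(a'(q))>0$.

For two bounding leaves with outer arcs $I_i=[p_i,q_i]$, enlarge each arc backwards to the end of the other. The enlarged arcs are complementary. So (1) expresses $-Y_{I_1}-Y_{I_2}$ as a positive combination of the $N_{a(q_i)}$ and $N_{a'(q_i)}$. Hence $\tau_{F,I_1}+\tau_{F,I_2}>0$. At most one recorded sign is negative, which proves the claim.

**Counting.** Define $D=D_F\circ P$ on the ideal arcs of each $F$. At zeros of $A$ we have $D=B$. So $w$ is the winding number of $(A,D)$, with jumps filled by vertical segments.

Passing an endpoint $p$ in the positive direction replaces $g_F,g_F'$ by $g_Fe^{\mu X},g_F'e^{\mu X'}$, for the arc starting at $p$. Thus $D$ jumps down if $A(p)>0$, and up if $A(p)<0$. Every sign change at a jump is therefore clockwise. If $D$ has $j$ sign changes at jumps and $n$ within arcs, then $2w\le n-j$.

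Suppose there are $k$ leaves, and hence $k+1$ faces. At each of the other $2k-j$ endpoints, one of the two adjacent faces records a sign change between $D$ and $\tau$, because the two values of $\tau$ are opposite. Therefore
$$n+(2k-j)\le2(k+1),$$
and $w\le1$. ∎

**Lemma 6.2.** *Suppose finitely many linear functionals span $(\mathbb R^4)^*$, and any three are independent. Then exactly three of them vanish at some nonzero vector.*

*Proof.* Modulo the first functional, the others define distinct, non-collinear points of a real projective plane. By the Sylvester–Gallai theorem, some line contains exactly two of them. ∎

*Proof of Theorem B.* By (F1), Proposition 6.1 applies to $\lambda=2\lambda_-$, and also to $2\lambda_+$ with $a,b$ exchanged. Hence $|w|\le1$ in every position without common points.

It suffices to show that $a'a^{-1}$ is Möbius, since (F1) then gives the same for $b'b^{-1}$. Suppose it is not.

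As the curve is not round, the support of $\lambda$ contains a leaf $(p,q)$. Choose $\alpha$ so that $A$ vanishes at $p$, $q$ and a third point. It is nonzero at some fourth point. Perturb $\alpha$ so that $A$ is generic and alternates in sign at these four points. Its zeros can then be labelled
$$p<\xi_1<\dots<\xi_n<p+\pi,\qquad n\ge4,\qquad \xi_1<q<\xi_n.$$

**Step 1: some $\beta$ makes $B$ vanish at every $\xi_j$.** Consider the functionals
$$\beta\mapsto\det\big(e(b(\xi_j)),\,\beta e(b'(\xi_j))\big)$$
on $2\times2$ matrices. Any three are independent, and their common kernel is spanned by the Möbius map matching the corresponding triples.

If the functionals span, Lemma 6.2 gives a position in which $B$ vanishes at exactly three of the $\xi_j$. Small changes of $\beta$ produce all eight sign patterns there. By (2), $w$ takes four values, which is impossible. So the functionals have a common kernel, and we may assume $B(\xi_j)=0$ for all $j$.

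**Step 2: a variation.** Let $I=(\xi_n-\pi,\xi_1)$. Choose a smooth nonnegative vector field, compactly supported in $a'(I)$ and positive at $a'(p)$. Let $\psi_\varepsilon$ be its flow, and put $a'_\varepsilon=\psi_\varepsilon a'$. For small $\varepsilon$, the function $a'_\varepsilon-a$ has the same zeros and signs as $A$.

Define $b'_\varepsilon(\xi_j)$ by the earthquake along $(a'_\varepsilon)_*\lambda$, keeping fixed the initial value on a leaf or gap that meets the interior of the ideal polygon spanned by the $\xi_j$. The relevant leaves that move have one endpoint in a compact subset of $I$ and the other in $(\xi_1,\xi_n)$. They form a relatively compact family. So only an initial factor of finite mass changes in each ordered product, and $b'_\varepsilon(\xi_j)$ is well defined and differentiable in $\varepsilon$.

Choose an increasing affine coordinate $z$ on the target circle with $\infty\in b'(I)$, and let $z_j$ be the coordinate of $b'(\xi_j)=b(\xi_j)$. Differentiate the ordered products using (1). A moving leaf whose other endpoint has coordinate $y$ contributes a nonnegative multiple of $(z-y)^2$ on $\{z>y\}$, or the negative of this on $\{z<y\}$, according to which side contains the base point. These two contributions differ by a quadratic polynomial. Hence
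$$x_j:=\frac{d}{d\varepsilon}\Big|_{0}z\big(b'_\varepsilon(\xi_j)\big)=\int\max(z_j-y,0)^2\,d\nu(y)+R_0(z_j),$$
where $R_0$ has degree at most two and $\nu$ is a finite positive measure on $(z_1,z_n)$. The measure $\nu$ is nonzero because $(p,q)$ lies in the support of $\lambda$.

For $z_1<y<z_n$, the third divided difference of $\max(z-y,0)^2$ at $z_1,z_2,z_3,z_n$ is positive; this is the positivity of the quadratic B-spline. So $(x_j)$ is not the list of values of a polynomial of degree at most two.

**Step 3: the contradiction.** For a polynomial $R$ of degree at most two, postcompose $b'_\varepsilon$ with the time $\varepsilon$ flow of the Möbius field $R(z)\partial_z$. In the coordinate $z$, the difference from $b$ at $\xi_j$ becomes
$$\varepsilon\,(x_j+R(z_j))+o(\varepsilon).$$
Apply Proposition 6.1 and (2) to truncations of $\lambda$, for both signs of $\varepsilon$. Whenever no term vanishes, we get
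$$\Big|\sum_j\epsilon_j\operatorname{sign}(x_j+R(z_j))\Big|\le2.$$
By scaling and continuity, the same bound holds for the functionals $(r,R)\mapsto rx_j+R(z_j)$ on $\mathbb R^4$, wherever none of them vanishes.

Any three of these functionals are independent, and by Step 2 they span. Near the vector given by Lemma 6.2, the signed sum takes four values spaced by $2$. They cannot all lie in $[-2,2]$. This contradiction proves the theorem. ∎
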